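\documentclass[12pt]{article}
\usepackage[left=1in,right=1in,top=1in,bottom=1.3in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\aaa}{{\mathcal A}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\x}{{\mathbf x}}
\newcommand{\y}{{\mathbf y}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Var}{Var}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cla}[thm]{Claim}
\newtheorem{opr}{Definition}

\title{Weak $\Delta$-systems of $(-1,0,1)$-vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A weak $\Delta$-system is a collection of sets whose pairwise intersections all have the same size or, more generally, a collection of $\{0,\pm1\}$-vectors whose pairwise scalar products are all equal. We show that every family of more than $r^{Ck}$ vectors with $k$ nonzero coordinates contains a weak $\Delta$-system of size $r$. For sets, this proves the conjecture of Erd\H os, Milner and Rado, the weak form of the sunflower conjecture. We also show that, for large $n$, every family of more than $\exp(n^{1-c})$ vectors in $\{0,\pm1\}^n$ contains a weak $\Delta$-system of size $\lfloor n^c\rfloor$. In this problem of Erd\H os and Szemer\'edi the earlier upper bounds were exponential in $n$, even for triples of sets.
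\end{abstract}

An intersection theorem says that a large family of sets has members that intersect in a prescribed way. For patterns formed by two sets there is a rich theory. Erd\H os, Ko and Rado \cite{EKR} treated disjoint pairs, and the theorems of Frankl and Wilson \cite{FW} and of Frankl and R\"odl \cite{FR} treat pairs with one prescribed intersection size. Patterns formed by three or more sets are much less understood. The best known of them is the {\it $\Delta$-system}, or sunflower, in which all pairwise intersections are the same set. Erd\H os and Rado \cite{ER} conjectured that any $C(r)^k$ sets of size $k$ contain a $\Delta$-system with $r$ members.

In 1974, Erd\H os, Milner and Rado \cite{EMR} introduced {\it weak $\Delta$-systems}, in which only the sizes of the pairwise intersections have to agree, and conjectured an exponential bound in this setting. Erd\H os and Szemer\'edi \cite{ES} asked the companion question, in which one fixes the size of the ground set instead of the size of the sets. The history of both problems is described in the survey of Kostochka \cite{Ko}.

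The two questions make sense for $\{0,\pm1\}$-vectors, with the scalar product in place of the size of the intersection. Such vectors became prominent through the work of Raigorodskii \cite{Rai} on the chromatic number of Euclidean space. Frankl and Kupavskii \cite{FK} argued for a systematic theory of their intersection patterns and pointed out that the methods developed for sets are hard to carry over. Recently Akhiiarov, Koshelev, Kupavskii and Raigorodskii \cite{AKKR} sharpened the linear-algebraic method for vectors with one forbidden scalar product.

In this paper we prove the conjecture of Erd\H os, Milner and Rado and give what is, to our knowledge, the first subexponential bound in the Erd\H os--Szemer\'edi problem. The proofs work directly with vectors. Their main ingredient is a lower bound for the probability that the scalar product of two random members of a family falls into a short interval. Unlike the Frankl--R\"odl theorem, it applies to families of any positive exponential rate, and even to somewhat smaller ones.

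\section{Equal scalar products}

Throughout, $[n]:=\{1,\ldots,n\}$, logarithms are natural, and $C$ stands for absolute constants whose values may change from line to line.

\begin{opr}
Let $\LL(n,k)$ be the set of vectors in $\{0,\pm1\}^n$ with exactly $k$ nonzero coordinates. Distinct vectors $\x_1,\ldots,\x_r$ form a weak $\Delta$-system of size $r$ if $\langle \x_i,\x_j\rangle$ is the same for all $i\ne j$.
\end{opr}

In the notation of \cite{FK}, $\LL(n,k)$ is the union of the layers $\V(n,k-\ell,\ell)$. Let $r\ge3$. Among families with no weak $\Delta$-system of size $r$, let $w(k,r)$ be the largest size of one contained in some $\LL(n,k)$, and let $W(n,r)$ be the largest size of one contained in $\{0,\pm1\}^n$. We write $w_+(k,r)$ and $W_+(n,r)$ for the same quantities for $\{0,1\}$-vectors, that is, for sets. Thus $w_+\le w$ and $W_+\le W$.

The conjecture of Erd\H os, Milner and Rado is that $w_+(k,3)\le C^k$. Axenovich, Fon-Der-Flaass and Kostochka \cite{AFK} proved that $w_+(k,3)\le (k!)^{1/2+o(1)}$. The best bound known to us comes from ordinary $\Delta$-systems.

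\begin{thm}[Alweiss, Lovett, Wu, Zhang \cite{ALWZ}; Rao \cite{Rao}; Bell, Chueluecha, Warnke \cite{BCW}]
For $k\ge2$ we have $w_+(k,r)\le (Cr\log k)^k$.
\end{thm}

In the Erd\H os--Szemer\'edi problem the known bounds are much further apart.

\begin{thm}[Frankl, R\"odl \cite{FR}; Kostochka, R\"odl \cite{KR}; Naslund \cite{Na}]\label{thmold}
For every $r$ there is $\eps_r>0$ such that $W_+(n,r)\le(2-\eps_r)^n$ for large $n$. For $r=3$ we have
$$2^{\Omega((n\log n)^{1/3})}\le W_+(n,3)\le (1.837+o(1))^n.$$
\end{thm}

Our main results are the following two theorems.

\begin{thm}\label{thmmain1}
There is an absolute constant $C$ such that $w(k,r)\le r^{Ck}$ for all $k\ge1$ and $r\ge3$.
\end{thm}

\begin{thm}\label{thmmain2}
Let $c=10^{-5}$. If $n$ is sufficiently large and $3\le r\le n^c$, then $W(n,r)\le\exp(n^{1-c})$.
\end{thm}

{\bf Construction.} Take the edge sets of the root-to-leaf paths in the complete $(r-1)$-ary tree of depth $k$. A weak $\Delta$-system of size $r$ would consist of paths that leave one vertex in $r$ different directions. Hence $w_+(k,r)\ge(r-1)^k$, and Theorem~\ref{thmmain1} is sharp up to the value of $C$.

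\vskip+0.1cm
{\bf Remark.} By Theorems~\ref{thmold} and~\ref{thmmain2}, $\log W(n,3)$ lies between $n^{1/3}$ and $n^{1-c}$ for large $n$. We have not optimized $c$. Theorem~\ref{thmmain2} has no analogue for ordinary $\Delta$-systems, since the $2^{n/2}$ transversals of $n/2$ disjoint pairs contain no $\Delta$-system of size $3$. Our argument does not prove the Erd\H os--Rado conjecture.

\subsection{Spread families}

Call the members of $[n]\times\{\pm1\}$ {\it elements}, and associate with a vector $\x$ the set of elements $F(\x):=\{(i,x_i):x_i\ne0\}$. As in \cite{ALWZ,KZ}, a nonempty family $\V$ is {\it $R$-spread} if, for every set $T$ of elements, the proportion of $\x\in\V$ with $T\subset F(\x)$ is at most $R^{-|T|}$. The family in the construction above is spread, but its members meet any small set of elements in very few points. We show that this is the only obstacle.

\begin{opr}
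A positive integer $N$ is $\eps$-heavy for $\V$ if there is a set $U$ of at most $N^3$ elements such that the proportion of $\x\in\V$ with $|F(\x)\cap U|\ge N$ is at least $e^{-\eps N}$.
\end{opr}

\begin{thm}\label{thmspread}
Put $\gamma:=10^{-4}$. There is an absolute constant $N_0$ with the following property. Let $r\ge3$ and $0<\eps\le1$, and let $\V\subset\LL(n,k)$ be $e^{2\eps}$-spread. Suppose that some $N\ge N_0$ with $N^\gamma\ge\max\{r,1/\eps\}$ is $\eps$-heavy for $\V$. Then $\V$ contains a weak $\Delta$-system of size $r$.
\end{thm}

We prove this in Section~\ref{secspread} and deduce Theorems~\ref{thmmain1} and~\ref{thmmain2} in Section~\ref{secmain}.

The proof starts from the usual greedy proof of Ramsey's theorem: pick a vector, pass to the vectors that have a popular scalar product with it, and repeat until some value has been used $r$ times. Done naively, this takes too many steps. We use only the values in one fixed interval, which is slightly shorter than the standard deviation of the scalar product. Then there are so few steps that the typical scalar product moves by much less than a standard deviation. The real task is to show that the interval stays popular throughout. For this we reweight the family (Section~\ref{secreg}), show that a noisy version of a random member has almost Gaussian entropy (Section~\ref{secnoise}), and turn this into a Fourier estimate with Beckner's inequality (Section~\ref{secprod}). Conditioning on a noisy observation is the idea behind Eldan's stochastic localization, see \cite{El}. Hypercontractive inequalities, which are close relatives of Beckner's, were applied to orthogonality between large subsets of the sphere by Klartag and Regev \cite{KlR}.

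\section{Proof of Theorem~\ref{thmspread}}\label{secspread}

For a matrix $A$, we write $\|A\|$ for the Frobenius norm and $\|A\|_\op$ for the operator norm. The relation $A\preceq B$ means that $B-A$ is positive semidefinite. We write $I(\cdot\,;\cdot)$ for mutual information and $D(\nu\|\mu)$ for relative entropy, and put $D_2(\nu\|\mu):=\log\E_\nu\frac{d\nu}{d\mu}$. We have $D\le D_2$, and neither quantity increases when the same, possibly random, map is applied to both distributions. We often use the Donsker--Varadhan inequality
\begin{equation}\label{eqdv}
\E_\nu Y\le D(\nu\|\mu)+\log\E_\mu e^{Y}.
\end{equation}
For this inequality and for Gaussian concentration see, e.g., \cite{BLM}.

\subsection{Marginals}

Let $\mu_0$ be the uniform distribution on $\V$. For a distribution $\nu$ on $\V$, the {\it marginal} of an element $\omega$ is $p_\omega:=\nu(\omega\in F(\x))$. We denote by $p_1\ge p_2\ge\ldots$ the list of all marginals, continued by zeros.

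\begin{lem}\label{lemmarg}
Let $0<\eps\le1$ and $N\ge4/\eps^2$, and suppose that no integer larger than $N$ is $\eps$-heavy for $\V$. Let $\nu$ be a distribution on $\V$ and put $L:=N+D(\nu\|\mu_0)/\eps$. Then for every positive integer $J$
$$p_J\le\frac{2L}J+2J^{-2/3},\qquad \sum_{j>J}p_j^{7/4}\le C\big(L^{7/4}J^{-3/4}+1\big),\qquad \sum_{j}p_j^{7/4}\le CL.$$
\end{lem}

\begin{proof}
For the first inequality we may assume that $J\le 2n$. Let $U$ consist of the $J$ elements with the largest marginals, and put $Y:=|F(\x)\cap U|$ and $m_0:=\max\{N,J^{1/3}\}$. An integer $m>m_0$ is not $\eps$-heavy and satisfies $m^3\ge J$, so $\mu_0(Y\ge m)<e^{-\eps m}$. Since $e^{\eps m_0/2}\ge\eps N/2\ge2/\eps\ge2$, we get
$$\E_{\mu_0}e^{\eps Y/2}\le e^{\eps m_0/2}+\sum_{m\ge1}e^{-\eps m/2}\le e^{\eps m_0/2}+\frac2\eps\le e^{\eps m_0}.$$
Now \eqref{eqdv} gives $Jp_J\le\E_\nu Y\le2L+2J^{1/3}$. The second inequality follows by summation. For the third, use the second with $J=\lceil L\rceil$ together with $p_j\le1$.
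\end{proof}

\subsection{Regular vectors}\label{secreg}

\begin{opr}
Let $\xi$ be a random vector with a finitely supported law $\mu$, and put $S:=\E\,\xi\xi^\top$. We call $\xi$ regular if
\begin{align}
\label{eqr1}\log\E e^{\langle u,\xi\rangle}&\le|u|^2/2&&\text{for every vector }u,\\
\label{eqr2}\log\E e^{\langle\xi,B\xi\rangle}&\le\tr(SB)+\|B\|^2&&\text{for every symmetric }B\text{ with }\|B\|_\op\le1/2.
\end{align}
\end{opr}

These are the sub-Gaussian condition and a form of the Hanson--Wright inequality. Expanding them at the origin, we see that $\E\xi=0$, that $S\preceq\Id$, and that $\Var\langle\xi,B\xi\rangle\le2\|B\|^2$ for every symmetric $B$. The image of a regular vector under a linear map of operator norm at most $1$ is regular. Let $\nu$ be any distribution on the support of $\mu$, and put $M_\nu:=\E_\nu\xi\xi^\top$. Then \eqref{eqdv} gives
\begin{align}
\label{eqmean}|\E_\nu\xi|^2&\le2D(\nu\|\mu),\\
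\label{eqcov}\tr\big(B(M_\nu-S)\big)&\le D(\nu\|\mu)+\|B\|^2\qquad\text{for symmetric }B\text{ with }\|B\|_\op\le1/2.
\end{align}
Only \eqref{eqr1}, with $u=\E_\nu\xi$, is needed for \eqref{eqmean}.

The next lemma makes any distribution regular. It is important that its cost involves neither $n$ nor $k$.

\begin{lem}\label{lemreg}
Let $\mu_1$ be a distribution on $\LL(n,k)$ and let $K>0$. There is a distribution $\mu$ with the same support such that, for $\x\sim\mu$ and $\ba:=\E_\mu\x$, the vector $\xi:=(\x-\ba)/\sqrt K$ is regular and its covariance matrix $S$ satisfies
$$D(\mu\|\mu_1)\le\frac{2|\ba|^2}K+\frac{\|S\|^2}2.$$
\end{lem}

\begin{proof}
For $\ba\in\R^n$ and a symmetric matrix $A\preceq\Id$, put $\xi:=(\x-\ba)/\sqrt K$, $Q:=2\Id-A$ and
$$\Theta(\ba,A):=\log\E_{\mu_1}e^{-\langle\xi,Q\xi\rangle}-\frac12\|A\|^2.$$
Since $Q\succeq\Id$, this function tends to $-\infty$ at infinity. Fix a pair $(\ba,A)$ that maximizes it, and let $\mu$ be proportional to $e^{-\langle\xi,Q\xi\rangle}\mu_1$.

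Comparing $\ba$ with $\ba+\frac12\sqrt K\,Q^{-1}u$, we get
$$\log\E_\mu e^{\langle u,\xi\rangle}\le\frac14\langle u,Q^{-1}u\rangle\le\frac{|u|^2}4.$$
Thus \eqref{eqr1} holds, $\ba=\E_\mu\x$ and $S\preceq\Id/2$. Comparing $A$ with $A+B$ and using Jensen's inequality, we get
\begin{equation}\label{eqvar}
\tr(SB)\le\log\E_\mu e^{\langle\xi,B\xi\rangle}\le\tr(AB)+\frac12\|B\|^2\qquad\text{whenever }A+B\preceq\Id.
\end{equation}
Small negative semidefinite $B$ show that $A\preceq S\preceq\Id/2$. Hence \eqref{eqvar} applies to all $B$ with $\|B\|_\op\le1/2$. This forces $A=S$ and proves \eqref{eqr2}.

Finally, $\tr S=(k-|\ba|^2)/K$ and $\Theta(\ba,A)\ge\Theta(0,0)=-2k/K$. Therefore
$$D(\mu\|\mu_1)=-\tr(QS)-\Theta(\ba,A)-\frac12\|S\|^2\le\frac12\|S\|^2-2\tr S+\frac{2k}K=\frac12\|S\|^2+\frac{2|\ba|^2}K.\qedhere$$
\end{proof}

\subsection{Adding noise}\label{secnoise}

From now on, $g$ denotes a standard Gaussian vector independent of $\xi$. The bound $Ct^2d$ in the next lemma would be easy to get. We need an exponent larger than $2$.

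\begin{lem}\label{lemnoise}
Let $\xi\in\R^d$ be regular, with $|\xi|^2\le d$, and let $0<t\le1$. The relative entropy of $\sqrt t\,\xi+g$ with respect to the centred Gaussian vector with the same covariance matrix is at most $Ct^{13/6}d$.
\end{lem}

\begin{proof}
Put $\sigma:=\|S\|\le\sqrt d$. For $0<s\le1$ put $X_s:=\sqrt s\,\xi+g$. Let $m_s(X)$ and $V_s(X)$ be the mean and the covariance matrix of $\xi$ conditioned on $X_s=X$, and put $\eta(s):=\E|m_s(X_s)|^2$. The average relative entropy of this conditional law with respect to $\mu$ is
\begin{equation}\label{eqinf}
I(\xi;X_s)\le\frac12\log\det(\Id+sS)\le\frac{sd}2,
\end{equation}
so \eqref{eqmean} gives $\eta(s)\le sd$. We shall improve this to
\begin{equation}\label{eqeta}
\eta(s)\le s\big(\sigma^2+Cs^{1/6}d\big).
\end{equation}
This is enough. Indeed, the relative entropy in the lemma equals $\frac12\log\det(\Id+tS)-I(\xi;X_t)$. We have $\log\det(\Id+tS)\le t\tr S-t^2\sigma^2/2+t^3d/3$, and the identity of Guo, Shamai and Verd\'u \cite{GSV} states that
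$$I(\xi;X_t)=\frac12\int_0^t\E|\xi-m_s(X_s)|^2\,ds=\frac12\int_0^t\big(\tr S-\eta(s)\big)\,ds.$$

For fixed $\xi$, expand the function $g\mapsto m_s(\sqrt s\,\xi+g)$ in Hermite polynomials, and let $m_s^{(j)}$ be its part of degree $j$. The Jacobian matrix of $m_s$ is $\sqrt s\,V_s$, so Gaussian integration by parts gives
$$m_s^{(1)}=\sqrt s\,\Sigma_s\,g,\qquad\text{where }\ \Sigma_s=\Sigma_s(\xi):=\E_gV_s(\sqrt s\,\xi+g)\succeq0.$$
In particular, $\E\|\Sigma_s\|^2\le\eta(s)/s\le d$. The next two claims control the parts of degrees $0$ and $1$.

\begin{cla}\label{clacouple}
Let $0<s\le T\le1$, and let $P=P(\xi)$ be an orthogonal projection depending on $\xi$. Given $\xi$, let $g,g'$ be jointly Gaussian standard vectors with $\E\,g'g^\top=P/2$. Put $X:=\sqrt s\,\xi+g$ and $X':=\sqrt T\,\xi+g'$. Then
$$\E\langle m_s(X),m_T(X')\rangle\le\sqrt{2\eta(s)\big(2T^2d+\E\rk P\big)}.$$
\end{cla}

\begin{proof}
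Let $\pi$ be the law of $(X,X')$, let $\pi_0$ be this law in the case $P=0$, and let $\pi_*$ be the standard Gaussian law on $\R^{2d}$. By convexity of relative entropy, $D(\pi\|\pi_0)\le\frac12\log\frac43\cdot\E\rk P$. If $\xi'$ is an independent copy of $\xi$, then a Gaussian integral and \eqref{eqr1} give
$$D_2(\pi_0\|\pi_*)=\log\E e^{(s+T)\langle\xi,\xi'\rangle}\le2T^2d.$$
Since $\pi_*$ is a product measure, \eqref{eqdv} implies that
$$I(X;X')\le D(\pi\|\pi_*)=D(\pi\|\pi_0)+\E_\pi\log\frac{d\pi_0}{d\pi_*}\le2D(\pi\|\pi_0)+D_2(\pi_0\|\pi_*)\le\E\rk P+2T^2d.$$
By Jensen's inequality, $m_T(X')$ satisfies \eqref{eqr1}. Applying the argument for \eqref{eqmean} to the law of $X'$ conditioned on $X$, we get $\E\big|\E[m_T(X')\mid X]\big|^2\le2I(X;X')$. The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{cla}\label{clalinear}
For $0<T\le1$ we have $\E\|\Sigma_T\|^2\le\sigma^2+7T^{1/4}d$.
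\end{cla}

\begin{proof}
Put $\tau:=T^{-3/4}\ge1$. Let $P=P(\xi)$ be the projection onto the span of the eigenvectors of $\Sigma_T$ with eigenvalues larger than $\tau$. Then $\E\rk P\le d/\tau^2=T^{3/2}d$. Apply Claim~\ref{clacouple} with this $P$ and $s=T$. For fixed $\xi$, write the Hermite expansion in an eigenbasis of $\Sigma_T$. Every Hermite polynomial makes a nonnegative contribution to $\E\langle m_T(X),m_T(X')\rangle$, and those of degree $1$ contribute $\frac T2\|\Sigma_TP\|^2$. Hence
$$\E\|\Sigma_TP\|^2\le\frac2T\sqrt{2Td\cdot3T^{3/2}d}\le5T^{1/4}d.$$

We turn to the small eigenvalues. Let $0\preceq A\preceq\tau\Id$, and let $\nu$ be a distribution with covariance matrix $V$, so that $V\preceq M_\nu$. Using \eqref{eqcov} with $B=(A-S)/(2\tau)$, we get
\begin{align*}
2\tr(AV)-\|A\|^2&\le\sigma^2+2\tr\big(S(M_\nu-S)\big)+2\tr\big((A-S)(M_\nu-S)\big)-\|A-S\|^2\\
&\le\sigma^2+2\tr\big(S(M_\nu-S)\big)+4\tau D(\nu\|\mu).
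\end{align*}
Take $A=\Sigma_T(\Id-P)$, let $\nu$ be the conditional law of $\xi$ given $X_T$, and average over $\xi$ and $g$. The left hand side averages to $\E\|A\|^2$, and $M_\nu$ averages to $S$. By \eqref{eqinf},
$$\E\|\Sigma_T(\Id-P)\|^2\le\sigma^2+2\tau Td=\sigma^2+2T^{1/4}d.\qedhere$$
\end{proof}

To prove \eqref{eqeta}, we compare two noise levels. Put $T:=s^{2/3}$ and $\rho:=\sqrt{s/T}=T^{1/4}$. We may realize $X_s$ as $\rho X_T+\sqrt{1-\rho^2}\,g''$, where $g''$ is an independent standard Gaussian vector. Then $m_s(X_s)=\E[m_T(X_T)\mid X_s]$, and the noises in $X_s$ and $X_T$ have correlation $\rho$. Therefore
$$\eta(s)=\E\langle m_s(X_s),m_T(X_T)\rangle=\sum_{j\ge0}\rho^j\,\E\big\langle m_s^{(j)},m_T^{(j)}\big\rangle,$$
where on the right both functions are evaluated at the same $g$. By Claim~\ref{clacouple} with $P=0$, the term $j=0$ is at most $2T\sqrt{d\,\eta(s)}$. By the Cauchy--Schwarz inequality, the term $j=1$ is at most $\rho\sqrt{\eta(s)\,T\,\E\|\Sigma_T\|^2}$, and the remaining terms add up to at most $\rho^2\sqrt{\eta(s)\,Td}$. With Claim~\ref{clalinear}, this gives
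$$\sqrt{\eta(s)/s}\le\sqrt{\sigma^2+7T^{1/4}d}+3T^{1/4}\sqrt d.$$
Since $T^{1/4}=s^{1/6}$ and $\sigma^2\le d$, inequality \eqref{eqeta} follows.
\end{proof}

\subsection{The scalar product of two random vectors}\label{secprod}

For two independent copies of a regular vector, the scalar product has mean $0$ and standard deviation $\|S\|$. It may miss any given value, for example for reasons of parity. We show that it cannot miss a short interval near $0$, even after conditioning.

\begin{lem}\label{lemwindow}
Let $d$ be sufficiently large, and let $\xi\in\R^d$ be regular with law $\mu$. Suppose that $|\xi|^2\le d$ and that $\sigma:=\|S\|$ satisfies $\sigma^2\ge d^{0.99}$. Then there is a subset $\G$ of the support of $\mu$ with $\mu(\G)\ge1/2$ such that
\begin{itemize}
\item[(i)] $|\xi|^2\ge\sigma^2/2$ for every $\xi\in\G$;
\item[(ii)] if $\nu$ is a distribution on $\G$, $\delta\ge d^{1/3}$, $z\in\R$, and each of $D_2(\nu\|\mu)$, $\delta$, $|z|$ is at most $\sigma/\log d$, then independent $\xi,\xi'\sim\nu$ satisfy
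$$\Pr\big[|\langle\xi,\xi'\rangle-z|\le\delta\big]\ge\frac\delta{20\sigma}.$$
\end{itemize}
\end{lem}

\begin{proof}
All $o(\cdot)$ terms below refer to $d\to\infty$ and are uniform in the other data. Put
$$t:=d^{-0.07},\qquad\Gamma:=\Id-tS,\qquad X:=\sqrt t\,\xi+\Gamma^{1/2}g,$$
and note that $t^2\sigma^2\ge d^{0.85}$. Let $f$ and $f_\nu$ be the densities of $X$ for $\xi\sim\mu$ and $\xi\sim\nu$, and let $\phi$ be the standard Gaussian density. For $\xi\sim\mu$, the covariance matrix of $X$ is $\Id$. Lemma~\ref{lemnoise}, applied to the regular vector $\frac12\Gamma^{-1/2}\xi$ with $4t$ in place of $t$, gives
$$\beta:=\int f\log\frac f\phi\le Ct^{13/6}d=o(t^2\sigma^2).$$
The negative part of $\log(f/\phi)$ has $f$-integral at most $1$, so the positive part has $f$-integral at most $\beta+1$. Let $\G$ be the set of those $\xi$ for which
$$\E_g\log\frac{f(X)}{\phi(X)}\le10(\beta+1),\qquad\big||\xi|^2-\tr S\big|\le5\sqrt d,\qquad\big|\langle\xi,\Gamma\xi\rangle-\tr(\Gamma S)\big|\le5\sqrt d.$$
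By the inequalities of Markov and Chebyshev, each condition fails with probability at most $1/10$. Part (i) follows from $\tr S\ge\sigma^2$. Since $\E_g|X|^2=d+t(|\xi|^2-\tr S)$, every $\xi\in\G$ satisfies
\begin{equation}\label{eqent}
\E_g\log f(X)\le-\frac d2\log(2\pi e)+o(t^2\sigma^2).
\end{equation}

Let $\nu$ be as in (ii), and put $Z:=\langle\xi,\xi'\rangle$ for independent $\xi,\xi'\sim\nu$.

\begin{cla}\label{cladecay}
If $|\theta|\le4d^{-1/3}$, then $|\E e^{i\theta Z}|\le\exp\big(-(1-o(1))\theta^2\sigma^2/2\big)$.
\end{cla}

\begin{proof}
We may assume that $\theta>0$. Put $\alpha:=\theta/t$, $\kappa:=\alpha^2$, $q:=1/\kappa$ and $p:=1/(1-\kappa)$. Then $1/p+1/q=1$ and $\kappa d=o(t^2\sigma^2)$.

We first bound $\|f_\nu\|_p$. For fixed $\xi$, we have
$$\log f(X)=\mathrm{const}-\frac{|g|^2}2+\log\E_{\zeta\sim\mu}e^{-\langle g,b\rangle-|b|^2/2},\qquad b:=\sqrt t\,\Gamma^{-1/2}(\xi-\zeta).$$
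As $|b|\le\sqrt d$, the last term is a $\sqrt d$-Lipschitz function $Y$ of $g$. For $s\ge0$, Gaussian concentration gives $\E e^{s(Y-\E Y)}\le e^{s^2d/2}$, and a direct computation gives $\E e^{s(d-|g|^2)/2}\le e^{s^2d/4}$. By the Cauchy--Schwarz inequality,
$$\log\E_gf(X)^s\le s\,\E_g\log f(X)+\frac32s^2d.$$
Now take $s=p-1\le1/2$. Again by the Cauchy--Schwarz inequality,
$$\int f_\nu^p\le\Big(\int f_\nu\cdot(f_\nu/f)^{2s}\Big)^{1/2}\Big(\int f_\nu\cdot f^{2s}\Big)^{1/2}.$$
By Jensen's inequality, the first factor is at most $e^{sD_2(\nu\|\mu)}\le e^{s\sqrt d}$. We bound the second one by the previous display and \eqref{eqent}. Since $s/p=\kappa$, we obtain
\begin{equation}\label{eqlp}
\log\|f_\nu\|_p\le\kappa\Big(-\frac d2\log(2\pi e)+o(t^2\sigma^2)\Big).
\end{equation}

Next we express $\E e^{i\theta Z}$ through $X$. Solving a quadratic equation for each eigenvalue of $\Gamma$, we find a symmetric matrix $H$ that commutes with $\Gamma$ and satisfies
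$$H=\alpha(\Id+H^2\Gamma^2),\qquad\|H-\alpha\Id\|_\op=O(\alpha^3).$$
Put $\lambda(\xi):=\exp\big(\frac\theta2\langle\xi,H\Gamma\xi\rangle\big)$ and $X':=\sqrt t\,\xi'+\Gamma^{1/2}g'$, with $g'$ an independent copy of $g$. A Gaussian integration in each coordinate of a common eigenbasis gives, for fixed $\xi,\xi'$,
$$\lambda(\xi)\lambda(\xi')\,\E_{g,g'}e^{i\langle X,HX'\rangle}=\det(\Id+H^2\Gamma^2)^{-1/2}e^{i\theta\langle\xi,\xi'\rangle}.$$
Define $h$ in the same way as $f_\nu$, but with the measure $\lambda\nu$ in place of $\nu$. Then
\begin{equation}\label{eqident}
\E e^{i\theta Z}=\det(\Id+H^2\Gamma^2)^{1/2}\iint e^{i\langle x,Hy\rangle}h(x)h(y)\,dx\,dy.
\end{equation}
We have $0\le h\le f_\nu\max_\G\lambda$. By the definition of $\G$,
\begin{equation}\label{eqweights}
\begin{split}
\log\Big(\det(\Id+H^2\Gamma^2)^{1/2}\max_\G\lambda^2\Big)&\le\kappa\Big(\frac12\tr\Gamma^2+t\tr(\Gamma S)+O(\sqrt d+\kappa d)\Big)\\
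&=\kappa\Big(\frac d2-\frac{t^2\sigma^2}2+o(t^2\sigma^2)\Big).
\end{split}
\end{equation}

Beckner's inequality \cite{Be} states that, for $1<p\le2$ and $\widehat h(y):=\int e^{-2\pi i\langle x,y\rangle}h(x)\,dx$, one has $\|\widehat h\|_q\le(p^{1/p}q^{-1/q})^{d/2}\|h\|_p$. Together with H\"older's inequality, it bounds the absolute value of the double integral in \eqref{eqident} by
\begin{equation}\label{eqbeck}
\det(2\pi H^{-1})^{\kappa}\big(p^{1/p}q^{-1/q}\big)^{d/2}\|h\|_p^2=\exp\Big(\kappa d\log(2\pi)+\frac{\kappa d}2+O(\kappa^2d)\Big)\|h\|_p^2.
\end{equation}
Here the factors $\alpha^{-\kappa d}$ and $q^{-d/(2q)}=\alpha^{\kappa d}$ cancel. We combine \eqref{eqlp}--\eqref{eqbeck}. The terms proportional to $\kappa d$ cancel too, and we are left with
$$\log|\E e^{i\theta Z}|\le-(1-o(1))\,\kappa t^2\sigma^2/2.$$
It remains to note that $\kappa t^2=\theta^2$.
\end{proof}

We can now prove (ii). Let $B$ be a nonnegative multiple of $M_\nu-S$ with $\|B\|=1/2$, if $M_\nu\ne S$. Then \eqref{eqcov} gives $\|M_\nu-S\|\le2D(\nu\|\mu)+1/2=o(\sigma)$. Since $\E Z^2=\|M_\nu\|^2$ and $z=o(\sigma)$, we get $\E(Z-z)^2\le(1+o(1))\sigma^2$. Hence the function $\chi(s):=\E\cos\big(s(Z-z)/\sigma\big)$ satisfies
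$$\chi(s)\ge1-(1+o(1))\frac{s^2}2,\qquad|\chi(s)|\le e^{-(1-o(1))s^2/2}\quad\text{for }|s|\le\frac{4\sigma}\delta,$$
where the second bound is Claim~\ref{cladecay}.

The function $\psi(y):=(1-y^2)(\sin y)^4/y^4$ is at most the indicator function of $[-1,1]$. Its Fourier transform $\Psi(s):=\int e^{-isy}\psi(y)\,dy$ is real, even, continuous and supported on $[-4,4]$, with $\Psi(0)=2\pi/3-\pi/2=\pi/6$. Since $\delta=o(\sigma)$, Fourier inversion and the bounds on $\chi$ give
\begin{align*}
\Pr[|Z-z|\le\delta]&\ge\E\,\psi\Big(\frac{Z-z}\delta\Big)=\frac\delta{2\pi\sigma}\int\Psi\Big(\frac{\delta s}\sigma\Big)\chi(s)\,ds\\
&\ge\frac\delta{12\sigma}\Big(\int_{-1}^1\Big(1-\frac{s^2}2\Big)ds-\int_{|s|>1}e^{-s^2/2}\,ds-o(1)\Big).
\end{align*}
The first integral equals $5/3$ and the second is less than $0.8$. This proves (ii).
\end{proof}

\subsection{Proof of Theorem~\ref{thmspread}}

Heavy integers are at most $k$, so we may assume that $N$ is the largest $\eps$-heavy integer. Then Lemma~\ref{lemmarg} applies. Recall that $r\le N^\gamma$ and $\eps\ge N^{-\gamma}$. All inequalities below hold once $N_0$ is large enough.

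\vskip+0.1cm
{\bf A shattered set.} Let $U$ be a set that shows that $N$ is heavy. The {\it trace} of $\x$ is $F(\x)\cap U$. Under $\mu_0$, traces of size at least $N$ have total probability at least $e^{-\eps N}$. Those of size at least $2N$ have total probability less than $e^{-2\eps N}$, because $2N$ is not heavy. Call a trace {\it popular} if its size is in $[N,2N)$ and its probability is at least $N^{-7N}$. There are at most $2N^{6N}$ traces of size less than $2N$, so the popular traces have total probability at least $e^{-\eps N}/2$. Each of them has probability at most $e^{-2\eps N}$, since $\V$ is spread. Hence there are at least $e^{\eps N}/2$ popular traces.

Put $m:=\lceil N^{1-2\gamma}\rceil$. We have $e^{\eps N}/2>N^{3m}\ge\sum_{j<m}\binom{|U|}j$. By the Sauer--Shelah lemma \cite{Sa,Sh}, there is an $m$-element set $U_1\subset U$ such that each of its subsets is the intersection of $U_1$ with some popular trace. Fix one such trace for every subset. Let $\mu_1$ be the average of the $2^m$ distributions obtained by conditioning $\mu_0$ on these traces. Then $\mu_1\le N^{7N}\mu_0$, and under $\mu_1$ the set $F(\x)\cap U_1$ is a uniformly random subset of $U_1$.

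\vskip+0.1cm
{\bf Regularization.} Apply Lemma~\ref{lemreg} to $\mu_1$ with $K:=N^{5\gamma}$, obtaining $\mu$, $\ba$, $\xi$ and $S$. From now on the marginals refer to $\mu$, and $L:=N+D(\mu\|\mu_0)/\eps$. By \eqref{eqmean}, conditioning on the event $\omega\in F(\x)$ gives $\xi$ a mean of length at most $\sqrt{2\log(1/p_\omega)}$. The $i$-th column of $S$ is $S_i=K^{-1/2}\,\E\,x_i\xi$, and so
\begin{equation}\label{eqcol}
|S_i|^2\le\frac4K\sum_{\omega=(i,\pm1)}p_\omega^2\log\frac1{p_\omega}\le\frac8K\sum_{\omega=(i,\pm1)}p_\omega^{7/4}.
\end{equation}
Also, $|\ba|^2\le\sum_\omega p_\omega^2$. Lemma~\ref{lemmarg} gives $\|S\|^2\le CL/K$ and $|\ba|^2\le CL$, and hence $D(\mu\|\mu_1)\le CL/K$. On the other hand,
$$L\le N+N^\gamma\big(7N\log N+D(\mu\|\mu_1)\big).$$
It follows that
\begin{equation}\label{eqL}
L\le N^{1+2\gamma},\qquad D(\mu\|\mu_1)\le CN^{1-3\gamma}=o(m),\qquad\|S\|^2\le N.
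\end{equation}
By subadditivity of entropy, $D(\mu\|\mu_1)$ is at least the sum over $\omega\in U_1$ of the relative entropies of a $p_\omega$-biased coin with respect to a fair one. Thus all but $o(m)$ elements of $U_1$ have marginals in $[1/3,2/3]$. They occupy at least $m/3$ coordinates $i$, and $\Var x_i\ge2/9$ for each of these.

Put $J:=\lceil N^{1+60\gamma}\rceil$. Call a coordinate {\it inner} if it carries one of the $J$ elements with the largest marginals, and {\it outer} otherwise. Let $d\le J$ be the number of inner coordinates. Write $\xi=(\xi_{\rm in},\xi_{\rm out})$. Both parts are regular. We denote their covariance matrices by $S_{\rm in}$, $S_{\rm out}$ and put $\sigma:=\|S_{\rm in}\|$. By Lemma~\ref{lemmarg} we have $p_J<1/3$, so the $m/3$ coordinates just found are inner. Using also \eqref{eqcol}, \eqref{eqL} and the second inequality of Lemma~\ref{lemmarg}, we obtain
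\begin{equation}\label{eqsigma}
N^{1-13\gamma}\le\frac m3\Big(\frac2{9K}\Big)^2\le\sigma^2\le N,\qquad\|S_{\rm out}\|^2\le N^{1-41\gamma}.
\end{equation}
In particular, $d\ge\sigma^2\ge d^{0.99}$, and $|\xi_{\rm in}|^2\le4d/K\le d$. So Lemma~\ref{lemwindow} applies to $\xi_{\rm in}$ and provides a set $\G$.

\vskip+0.1cm
{\bf The greedy process.} We have $\Var\langle\ba,\x\rangle\le K|\ba|^2\le N^{1+8\gamma}$. By Chebyshev's inequality and the pigeonhole principle, there is a subfamily $\aaa_0$ of the support of $\mu$, with $\mu(\aaa_0)\ge1/N$, on which $\xi_{\rm in}\in\G$ and $\langle\ba,\x\rangle$ stays in an interval of length $1$. Put
$$\delta:=\sigma N^{-8\gamma},\qquad b:=\sigma N^{-\gamma},\qquad q:=\lfloor5K\delta\rfloor\le\sqrt N.$$
Let $\xi,\xi'$ correspond to $\x,\y\in\aaa_0$. Call the pair $\x,\y$ {\it central} if $|\langle\xi,\xi'\rangle|\le2\delta$. By Lemma~\ref{lemwindow}(i), the two vectors of a central pair are distinct. Since
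$$\langle\x,\y\rangle=K\langle\xi,\xi'\rangle+\langle\ba,\x\rangle+\langle\ba,\y\rangle-|\ba|^2,$$
the scalar products of central pairs are integers in a fixed interval of length $4K\delta+2$. Hence they take at most $q$ values.

For a nonempty $\aaa\subset\aaa_0$, put
$$\Pi(\aaa):=\max_{u\in\R^n}\Big(\log\E_\mu\big[\mathbf 1_\aaa\,e^{\langle u,\xi\rangle}\big]-|u|^2\Big).$$
The maximum exists by \eqref{eqr1}, and $\Pi(\aaa_0)\ge-\log N$.

\begin{cla}\label{clastep}
If $\Pi(\aaa)\ge-b/2$, then there are $\x\in\aaa$ and a nonempty $\aaa'\subset\aaa$ with $\Pi(\aaa')\ge\Pi(\aaa)-\log N$ such that the pairs $\x,\y$ with $\y\in\aaa'$ are all central and have the same scalar product.
\end{cla}

\begin{proof}
Let $u$ attain the maximum in $\Pi(\aaa)$, and let $\nu$ be proportional to $\mathbf 1_\aaa\,e^{\langle u,\xi\rangle}\mu$. By \eqref{eqr1},
$$D_2(\nu\|\mu)\le2|u|^2-2\big(\Pi(\aaa)+|u|^2\big)\le b.$$
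By the choice of $u$, we have $\log\E_\nu e^{\langle u',\xi\rangle}\le2\langle u,u'\rangle+|u'|^2$ for all $u'$. So the covariance matrix of $\xi$ under $\nu$ is at most $2\Id$.

Take independent $\x,\y\sim\nu$, and put $Z:=\langle\xi_{\rm in},\xi'_{\rm in}\rangle$ and $Y:=\langle\xi_{\rm out},\xi'_{\rm out}\rangle$. Let $v$ and $V\preceq2\Id$ be the mean and the covariance matrix of $\xi_{\rm out}$ under $\nu$. By \eqref{eqmean}, $\E Y=|v|^2\le2b$. Inequality \eqref{eqcov} for $\xi_{\rm out}$, with $B=V/4$, gives
$$\|V\|^2\le\tr(VS_{\rm out})+4b+\frac14\|V\|^2\le\|S_{\rm out}\|^2+4b+\frac12\|V\|^2.$$
Hence, by \eqref{eqsigma},
$$\Var Y=2\langle v,Vv\rangle+\|V\|^2\le2\|S_{\rm out}\|^2+16b\le3N^{1-41\gamma}.$$
As $\delta^2\ge N^{1-29\gamma}$, we get $\Pr[|Y-\E Y|>\delta]\le3N^{-12\gamma}$. On the other hand, Lemma~\ref{lemwindow}(ii) with $z=-\E Y$ gives $\Pr[|Z+\E Y|\le\delta]\ge N^{-8\gamma}/20$. Therefore the pair $\x,\y$ is central with probability at least $N^{-8\gamma}/40$.

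By averaging, there are $\x\in\aaa$ and a value $s$ such that the family $\aaa'$ of those $\y\in\aaa$ that form a central pair with $\x$ and satisfy $\langle\x,\y\rangle=s$ has $\nu(\aaa')\ge N^{-8\gamma}/(40q)\ge1/N$. Using the same $u$ in the definition of $\Pi(\aaa')$, we get $\Pi(\aaa')\ge\Pi(\aaa)+\log\nu(\aaa')$.
\end{proof}

We have $rq\le5\sigma N^{-2\gamma}$, and so $(rq+1)\log N\le b/2$. Starting from $\aaa_0$, we can therefore apply Claim~\ref{clastep} $rq$ times in succession. This gives distinct vectors $\x_1,\ldots,\x_{rq}\in\V$ and values $s_1,\ldots,s_{rq}$ such that $\langle\x_i,\x_j\rangle=s_i$ whenever $i<j$. There are at most $q$ different values among the $s_i$, so one of them occurs at least $r$ times. The corresponding vectors form a weak $\Delta$-system.\qed

\section{Proofs of Theorems~\ref{thmmain1} and~\ref{thmmain2}}\label{secmain}

We use the standard passage to a spread family. Let $\V\subset\LL(n,k)$ be nonempty and let $R>1$. For a set $T$ of elements, let $\V(T)$ be obtained by taking all $\x\in\V$ with $T\subset F(\x)$ and replacing the coordinates that occur in $T$ by zeros. Choose $T$ so that $R^{|T|}|\V(T)|$ is as large as possible. Then $\V':=\V(T)$ is $R$-spread, $|\V'|\ge R^{-k}|\V|$, and $\V'\subset\LL(n,k')$ with $k':=k-|T|$. All scalar products have decreased by $|T|$, so it is enough to find a weak $\Delta$-system in $\V'$.

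\begin{proof}[Proof of Theorem~\ref{thmmain1}]
Put $N:=\max\{N_0,r^{1/\gamma}\}$ and $R:=r^{C_1}$, where $C_1$ is a large absolute constant. Suppose that $|\V|>R^k$. Then $|\V'|>1$, and so $k'\ge1$. If some integer larger than $N$ is $1$-heavy for $\V'$, then we are done by Theorem~\ref{thmspread} with $\eps=1$.

Otherwise, apply Lemma~\ref{lemmarg} to the uniform distribution on $\V'$. All its marginals are at most $1/R$. So the probability that two independent random members of $\V'$ have a common nonzero coordinate is at most
$$2\sum_\omega p_\omega^2\le2R^{-1/4}\sum_\omega p_\omega^{7/4}\le CNR^{-1/4}<r^{-2},$$
provided that $C_1$ is large enough. Hence, with positive probability, $r$ independent random members have pairwise disjoint supports. They are nonzero, so they are distinct, and all their scalar products are equal to $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmmain2}]
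A family of more than $\exp(n^{1-c})$ vectors has a subfamily $\V\subset\LL(n,k)$, for some $k$, with $|\V|\ge\exp(n^{1-c})/(n+1)$. Put $\eps:=n^{-c}/8$ and $R:=e^{2\eps}$. For large $n$ we have
$$(2n)^{k'}\ge|\V'|\ge e^{-2\eps n}|\V|\ge\exp(n^{1-c}/2),$$
and so $k'\ge\sqrt n$. The set of all $2n$ elements shows that $N:=k'$ is $\eps$-heavy for $\V'$. Moreover, $N^\gamma\ge n^{5c}\ge\max\{r,1/\eps\}$. By Theorem~\ref{thmspread}, the family $\V'$ contains a weak $\Delta$-system of size $r$.
\end{proof}

\end{document}
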